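\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\def\A{{\mathbb A}}\def\P{{\mathbb P}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}\def\LL{{\mathbb L}}\def\Gm{{\mathbb G}_m}
\def\O{{\mathcal O}}\def\U{{\mathcal U}}\def\N{{\mathcal N}}
\def\ma{{\mathfrak a}}\def\mb{{\mathfrak b}}\def\mm{{\mathfrak m}}
\def\Kh{\widehat K}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[On the McKay formula in the Grothendieck ring]
{On the McKay formula in the Grothendieck ring of varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{McKay correspondence, Grothendieck ring}
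\maketitle

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $0$. Varieties are
quasiprojective over $k$ and need not be connected. Let a finite group $G$ act on
a smooth equidimensional variety $X$. We call the action \emph{Gorenstein} if every
stabilizer $G_x$ embeds into $SL(T_xX)$. Let $\pi:Y\to X/G$ be a crepant
resolution; we always take $\pi$ projective. The subject of this note is the
\emph{McKay formula}
\begin{equation}\label{mckay}
[Y]=\sum_{[g]}\sum_{a\ge0}\,[X^g_a/C(g)]\,\LL^a
\end{equation}
in the Grothendieck ring $K_0(V_k)$ of varieties. G\"ottsche's formula for the
class of the Hilbert scheme of points on a surface $S$ is the case $X=S^n$,
$G=\mathfrak S_n$. He proposed that (\ref{mckay}) holds for all projective $X$
(\cite{Go}, Section 7, (2)). We show that this is false. After completion, and
with rational coefficients, we find exactly the groups for which it is true.

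\begin{thm}\label{main}
Let $G$ be a finite group.
\begin{enumerate}
\item If all Sylow subgroups of $G$ are abelian, then (\ref{mckay}) holds in $\Kh$
for every Gorenstein action of $G$ and every crepant resolution.
\item Otherwise there are a Gorenstein action of $G$ on a projective variety $X$
and a crepant resolution for which (\ref{mckay}) fails in $\Kh$, and hence in
$K_0(V_k)$. If $Z(G)\cap[G,G]\ne1$, then $X$ can be chosen connected.
\end{enumerate}
\end{thm}

Here $\LL=[\A^1]$, and $\Kh$ is the completion of $K_0(V_k)[\LL^{-1}]\otimes\Q$ by
dimension. In (\ref{mckay}) the first sum is over the conjugacy classes, $C(g)$ is
the centralizer, and $X^g_a$ is the part of the fixed locus where $g$ has age $a$.
To define the age fix compatible primitive roots of unity $\zeta_r$. If $g$ acts on
$T_xX$ with eigenvalues $\zeta_r^{a_i}$, $0\le a_i<r$, its age at $x$ is
$\sum a_i/r$.

In two cases the formula holds just as proposed, with no localization or completion.

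\begin{thm}\label{exact}
If $G$ is abelian, or if $\dim X\le3$, then (\ref{mckay}) holds in $K_0(V_k)$.
\end{thm}

Thus a nilpotent group satisfies (\ref{mckay}) in $K_0(V_k)$ for all its
Gorenstein actions on connected varieties if and only if it is abelian. The bound
on the dimension is also sharp.

\begin{thm}\label{four}
The quaternion group $Q_8$ has a Gorenstein action on an abelian fourfold $X$,
preserving a symplectic form, such that $X/Q_8$ has a crepant resolution for which
(\ref{mckay}) fails in $\Kh$.
\end{thm}

The McKay correspondence was established by motivic integration in \cite{Ba},
\cite{D-L}, and for global quotients in \cite{Ya}, \cite{L-P}. In the last three
papers the ring is completed, and a relation is imposed which identifies the class
of a finite linear quotient of a vector space with that of the vector space. This
relation does not hold in the ring itself \cite{Ek2}. Esser and Scavia \cite{E-S}
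found resolutions of quotients with $[Y]\not\equiv[X/G]$ modulo $\LL$. The
examples in \cite{Ek2} and \cite{E-S} come from counterexamples to Noether's
problem and do not concern crepant resolutions. Satriano and Usatine \cite{S-U}
proved a form of (\ref{mckay}) with quotient stacks in place of quotient
varieties. Part (1) of Theorem \ref{main} relies on it.

For part (1) we also use Ganz's idea of obtaining relations in the Grothendieck
ring from isomorphic permutation lattices, as presented in \cite{B-L}, Section 2.
Part (2) adapts the construction of Godeaux and Serre \cite{Se}. The obstruction
is a Brauer class: an exceptional divisor can be a twisted projective bundle, and
the right hand side of (\ref{mckay}) does not see the twist.

Two other questions of \cite{Go}, on birational Calabi--Yau varieties and on
cancellation for Chow motives, are not settled here. We comment on them at the end.

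\section{Grothendieck rings of varieties and stacks}

The completion $\Kh$ is taken with respect to the subspaces spanned by the
$[Z]\LL^{-i}$ with $i-\dim Z\ge m$. Put $K=K_0(V_k)\otimes_{\Z[\LL]}\Q(\LL)$.
Nonzero polynomials in $\LL$ are invertible in $\Kh$, so $K$ maps to $\Kh$.

For a $G$-variety $X$ choose an embedding $G\subset GL_N$ and set
$$\{X/G\}=[(X\times GL_N)/G]\,/\,[GL_N]\in K.$$
This is the class of the quotient stack.

\begin{rem}\label{stack}
The class $\{X/G\}$ is additive in $X$ and depends only on the quotient stack
\cite{Ek1}. We use the following standard rules.
\begin{enumerate}
\item $\{(G\times^HX)/G\}=\{X/H\}$ for $H\subset G$.
\item If a normal subgroup $N$ acts freely, then $\{X/G\}=\{(X/N)/(G/N)\}$.
In particular $\{X/G\}=[X/G]$ for a free action.
\item Replacing $X$ by an equivariant vector bundle of rank $r$ multiplies
$\{X/G\}$ by $\LL^r$. Replacing it by an equivariant $\Gm$-torsor multiplies it by
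$\LL-1$.
\end{enumerate}
\end{rem}

For a Gorenstein action let $I_aX=\coprod_{g\in G}X^g_a$, with its natural
$G$-action. The right hand side of (\ref{mckay}) is $\sum_a[I_aX/G]\LL^a$.

\begin{thm}[\cite{S-U}, Theorem D, applied to the quotient stack]\label{su}
For a Gorenstein action and a crepant resolution $Y\to X/G$ one has
$[Y]=\sum_a\{I_aX/G\}\LL^a$ in $\Kh$.
\end{thm}

To show that classes differ we use two invariants. Fix a prime $p$. For $Z$ smooth
and projective let $t_i(Z)$ be the length of the torsion of the \'etale cohomology
group $H^i(Z,\Z_p)$; compare \cite{Ek1}. Let $n_i(Z)$ be the rank of the
intersection pairing $CH^i(Z)/p\times CH_i(Z)/p\to\F_p$.

\begin{lem}\label{measure}
The assignments $Z\mapsto\sum t_i(Z)u^i$ and $Z\mapsto\sum n_i(Z)u^{2i}$ extend to
additive maps $\Kh\to\Q((u^{-1}))$.
\end{lem}

\begin{proof}
Both are defined for Chow motives $M$ with integer coefficients. For $n_i$ one
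uses the composition $\Hom(L^i,M)\times\Hom(M,L^i)\to\Z$, where $L$ is the
Lefschetz motive. Both are additive for direct sums, and tensoring with $L$
multiplies them by $u^2$. By the blowup and projective bundle formulas and
Bittner's presentation of $K_0(V_k)$ by blowup relations \cite{Bi}, they extend
additively to $K_0(V_k)[\LL^{-1}]$. The class of a variety of dimension $d$ is a
combination of classes of smooth projective varieties of dimension at most $d$, so
its image has degree at most $2d$. Hence the maps extend to $\Kh$.
\end{proof}

\section{The stratification of $X/G$ and $Y$}

We prove Theorem \ref{exact} one stratum at a time. Say that the formula
\emph{holds over} a locally closed $Z\subset X/G$ if it holds in $K_0(V_k)$ with
$Y$ and the $I_aX/G$ replaced by the preimages of $Z$. First we show that crepant
resolutions come from linear models.

\begin{lem}\label{model}
Let $H\subset SL(V)$ be finite, and let $T\subset GL(V)$ be a torus which commutes
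with $H$ and contains the scalars. Let $\phi:W\to V/H$ be smooth and
$z\in\phi^{-1}(0)$ a closed point. Over some neighbourhood of $z$, any crepant
resolution $\pi:Y\to W$ is the pullback of a $T$-equivariant crepant resolution
$Y_1\to V/H$.
\end{lem}

\begin{proof}
We shrink $W$ around $z$ whenever needed. Run the minimal model program over $V/H$
on a $T$-equivariant resolution. By \cite{BCHM} this gives a projective crepant
birational morphism $\pi_0:Y_0\to V/H$ with $Y_0$ terminal. It is equivariant
because $T$ is connected. Then $Y'=W\times_{V/H}Y_0$ is terminal and crepant over
$W$. The exceptional divisors of both $Y$ and $Y'$ are exactly the exceptional
divisors of discrepancy $0$ over $W$. So $Y$ and $Y'$ are isomorphic in
codimension one. Let $D$ be a $\pi$-ample divisor and $D'$ its transform on $Y'$.

We claim that $D'$ is linearly equivalent to the pullback of a $T$-invariant Weil
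divisor $D_0$ on $Y_0$. The class group of $\O_{W,z}$ injects into that of its
completion. The latter is $\Hom(H,k^*)$, as is the class group of $V/H$. So every
class on $W$ comes from $V/H$ near $z$. There it is represented by an
$H$-semi-invariant polynomial, which can be taken to be a $T$-eigenvector.

It remains to see that every exceptional prime divisor $E\subset Y_0$ has
irreducible preimage in $Y'$. Let $E^\nu$ be its normalization. The ring
$H^0(E^\nu,\O)$ is a graded domain, finite over $k[V]^H$, so the fibre of $E^\nu$
over $0$ is connected. The pullback of $E^\nu$ to $W$ is normal, proper over $W$,
and has connected fibre over $z$. After shrinking $W$ it is irreducible. This
proves the claim.

Put $\mathcal S=\bigoplus_m\pi_{0*}\O(mD_0)$. By flat base change
$\phi^*\mathcal S\simeq\bigoplus_m\pi_*\O(mD)$. So $\mathcal S$ is finitely
generated at $0$, and by $\Gm$-equivariance everywhere. Thus $Y$ is the pullback
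of $Y_1=\Proj\mathcal S$. As $\phi$ is smooth, $Y_1$ is smooth and crepant near
the fibre over $0$. By the $\Gm$-action it is so everywhere.
\end{proof}

\begin{lem}\label{fibre}
Let $F$ be the fibre of $Y_1$ over $0$. Assume that $H$ is abelian and $T$ is a
maximal torus, or that $\dim V\le3$. Then $[F]=\sum_{[h]}\LL^{a(h)}$ in
$K_0(V_k)$, where $[h]$ runs over the conjugacy classes of $H$ and $a(h)$ is the age.
\end{lem}

\begin{proof}
In the first case this is the toric count of \cite{B-D}. Let $r=\dim V$, and let
$N\supset\Z^r$ be the cocharacter lattice of $T/H$. The variety $Y_1$ is given by
a subdivision of the positive orthant into regular cones whose generators have
coordinate sum $1$. The fibre $F$ is the union of the orbits of the cones $\sigma$
which meet the open orthant. Count the points of $N$ in the open orthant by their
coordinate sum, first by cones and then by cosets of $\Z^r$:
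$$\sum_\sigma\Big(\frac t{1-t}\Big)^{\dim\sigma}
=\sum_{h\in H}\frac{t^{r-a(h)}}{(1-t)^r}.$$
Setting $t=\LL^{-1}$ and multiplying by $(\LL-1)^r$ gives the identity of
polynomials $\sum_\sigma(\LL-1)^{r-\dim\sigma}=\sum_h\LL^{a(h)}$.

In the second case let $F_i$ be the components of the $\Gm$-fixed locus of $Y_1$.
They are smooth and projective. By \cite{BB}, $F$ is a disjoint union of affine
bundles over the $F_i$, namely of the repelling sets. By \cite{Ba}, \cite{D-L} the
virtual Poincar\'e polynomial of $F$ is $\sum_{[h]}u^{2a(h)}$. So the $F_i$ have
no odd cohomology, and those of dimension one are rational. If $F_i$ is a surface,
its attracting set is open in $Y_1$. Then $F_i$ is unirational, hence rational.
Therefore $[F]$ lies in $\Z[\LL]$, and is determined by its Poincar\'e polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
Let $z\in X/G$ be a closed point, $x$ a point above it, and $H=G_x$.

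Suppose first that $G$ is abelian. Choose an invariant affine neighbourhood $U$ of
$Gx$ on which all stabilizers lie in $H$. Take a basis of $H$-eigenvectors of the
conormal space of $U^H$ at $x$, and extend their characters to characters
$\chi_1,\dots,\chi_r$ of $G$. The $i$-th vector extends to a $\chi_i$-eigensection
of the conormal bundle over $Gx$. By complete reducibility this lifts to a
$\chi_i$-eigenfunction $f_i$ in the ideal of $U^H$. In the same way every
character of $G/H$ has an eigenfunction without zeros on $Gx$.

Let $\Lambda=\{m\in\Z^r\mid\chi^m|_H=1\}$. After shrinking $U$, the $f_i$ cut out
$U^H$, and there is a homomorphism $m\mapsto u_m$ from $\Lambda$ to $\O(U)^*$ such
that $u_m$ has character $\chi^m$. (Choose it on a basis of $\Lambda$.) The
invariant functions $f^m/u_m$, for $m\in\Lambda\cap\Z_{\ge0}^r$, define a morphism
$$\phi:U/G\to\A^r/H,\qquad \phi^{-1}(0)=U^H/G.$$
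The completed local ring at $z$ is $\widehat\O_{X,x}^H$. Its group of units is
divisible, so there $m\mapsto u_m$ extends to $\Z^r$. Then $\phi$ is induced by
the functions $f_i/u_{e_i}$, which together with some $H$-invariant functions form
coordinates at $x$. Hence $\phi$ is smooth at $z$.

By Lemma \ref{model}, $Y$ is a product with fibre $F$ over a neighbourhood of $z$
in $U^H/G$. Over the same set, $I_aX/G$ consists of one copy of the base for each
$h\in H$ of age $a$. By Lemma \ref{fibre} the formula holds over every subvariety
of this neighbourhood. Finitely many such neighbourhoods cover the locus with
stabilizer $H$, and (\ref{mckay}) follows.

Now let $\dim X\le3$. For a suitable $H$-invariant neighbourhood $U$ of $x$ there
are \'etale maps $X/G\leftarrow U/H\to T_xX/H$. By the two lemmas the formula
holds over every closed point. It clearly holds over the smooth locus. So it is
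enough to prove it over a dense open subset $Z$ of each curve in the singular locus.

Over the generic point of $Z$ we have the minimal resolution of a Du Val
singularity. The reduced geometric fibre is a tree of smooth rational curves. The
Galois group fixes a vertex or an edge of the dual tree. So the fibre has a
$k(Z)$-point $o$; in the case of a vertex this is Tsen's theorem. Delete from each
component its point nearest to $o$. This partitions the complement of $o$ into
affine lines, compatibly with the Galois action. After shrinking $Z$ we get
$[\pi^{-1}(Z)]=[Z]+\LL[Z']$, where $Z'\to Z$ is the \'etale cover parametrizing
the components.

The nontrivial elements of the geometric stabilizer have age $1$. Their conjugacy
classes correspond bijectively to the components: to $h$ one attaches the monomial
valuation given by its eigenvectors and the exponents of its eigenvalues
\cite{I-R}. This bijection depends only on the $\zeta_r\in k$, so it is Galois
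equivariant. After shrinking again, $Z'$ is the preimage of $Z$ in $I_1X/G$. So
the formula holds over $Z$.
\end{proof}

\section{Proof of the main result}

By Theorem \ref{su}, part (1) of Theorem \ref{main} follows from the next
statement, applied to the $I_aX$.

\begin{prop}\label{coarse}
If the Sylow subgroups of $G$ are abelian, then $\{X/G\}=[X/G]$ in $K$ for every
$G$-variety $X$.
\end{prop}

Its proof takes three lemmas. In the first two $G$ is any finite group.

\begin{nota}
Let $R(G)$ be the Grothendieck ring of $G$-varieties, tensored over $\Z[\LL]$ with
$\Q(\LL)$. We extend $[\,\cdot\,/G]$ and $\{\,\cdot\,/G\}$ linearly to $R(G)$.
Write $x\equiv y$ if $\{xX/G\}=\{yX/G\}$ for all $G$-varieties $X$. This is
congruence modulo an ideal. By Remark \ref{stack}(1) it is preserved by induction
from subgroups.

Let $B(G)$ be the Burnside ring of finite $G$-sets, tensored with $\Q(\LL)$. It
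maps to $R(G)$. The marks $m_H(\Omega)=|\Omega^H|$ identify $B(G)$ with a product
of copies of $\Q(\LL)$, one for each conjugacy class of subgroups. For a finite
$G$-set $\Omega$ define a unit $Q_\Omega\in B(G)$ by
$$m_H(Q_\Omega)=\prod_{O\in\Omega/H}(\LL^{|O|}-1).$$
For a $\Z G$-lattice $M$ let $T_M$ be the torus with character group $M$.
\end{nota}

The next lemma is a variant of the computation in \cite{Ro} and \cite{B-L},
Lemma 2.2.

\begin{lem}\label{torus}
Let $V=\bigoplus_{\omega\in\Omega}V_\omega$ be a representation in which $G$
permutes the lines $V_\omega$ as it permutes $\Omega$. Then
$\big[\prod_\omega(V_\omega\smallsetminus0)\big]\equiv Q_\Omega$.
\end{lem}

\begin{proof}
Let $J$ run over representatives of the orbits of subsets of $\Omega$, with
stabilizers $G_J$. Sorting vectors by their support gives
$$\sum_J\Ind_{G_J}^G\Big[\prod_{\omega\in J}(V_\omega\smallsetminus0)\Big]
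=[V]\equiv\LL^{|\Omega|}.$$
Also $\sum_J\Ind_{G_J}^GQ_J=\LL^{|\Omega|}$. Indeed its mark at $H$ is the sum of
$\prod_{O\in J/H}(\LL^{|O|}-1)$ over all $H$-stable subsets $J$. The lemma follows
by induction on $|\Omega|$, for all groups at once.
\end{proof}

A finite group is \emph{hypoelementary} if, for some prime $p$, it has a normal
$p$-subgroup with cyclic quotient. For finite $G$-sets $\Omega,\Omega'$ the
following are equivalent:
\begin{itemize}
\item[(a)] $|\Omega^H|=|\Omega'^H|$ for all hypoelementary $H\subset G$;
\item[(b)] $\Z_p[\Omega]\simeq\Z_p[\Omega']$ as $G$-modules for all primes $p$;
\item[(c)] $\Z[\Omega]^{\oplus m}\simeq\Z[\Omega']^{\oplus m}$ for some $m>0$.
\end{itemize}
The equivalence of (a) and (b) is Conlon's theorem (\cite{Co}, \cite{C-R},
\S81). That of (b) and (c) is due to Jacobinski \cite{Ja}.

\begin{lem}\label{brauer}
Let $\theta\in B(G)$ satisfy $m_H(\theta)=0$ for all hypoelementary $H$. Then
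$\{\theta X/G\}=0$ and $[\theta X/G]=0$ for every $G$-variety $X$.
\end{lem}

\begin{proof}
The elements $\theta\equiv0$ form an ideal in a product of fields. So for the
first assertion it suffices to find, for each $H$ which is not hypoelementary,
such an element with $m_H\ne0$. As $m_H(\Ind_H^Gx)=[N_G(H):H]\,m_H(x)$, we may
assume $H=G$.

Choose $G$-sets $\Omega,\Omega'$ whose marks agree at all proper subgroups and
differ at $G$. After passing to multiples, $\Z[\Omega]\simeq\Z[\Omega']$. The
corresponding tori are equivariantly isomorphic, so $Q_\Omega\equiv Q_{\Omega'}$
by Lemma \ref{torus}. We have $|\Omega|=|\Omega'|$, and the coefficient of
$\LL^{|\Omega|-1}$ in $m_G(Q_\Omega)$ is $-|\Omega^G|$. Hence
$m_G(Q_\Omega-Q_{\Omega'})\ne0$.

For the second assertion we may take $\theta=[\Omega]-[\Omega']$ with
$\Z[\Omega]\simeq\Z[\Omega']$. Stratify $X$ by stabilizers and replace $G$ by a
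normalizer. Then a normal subgroup $N$ acts trivially and $G/N$ acts freely. So
$[\theta X/G]=\{\bar\theta X/(G/N)\}$ with $\bar\theta=[\Omega/N]-[\Omega'/N]$.
Taking coinvariants gives $\Z[\Omega/N]\simeq\Z[\Omega'/N]$. Thus the first
assertion applies to $\bar\theta$.
\end{proof}

\begin{lem}\label{genus}
Let $C$ be cyclic and $T=T_{\Z C}$. If $M$ is a projective $\Z C$-module of rank
$r$, then $[T_M]\equiv[T]^r$ in $R(C)$.
\end{lem}

\begin{proof}
We compute modulo $\equiv$, where $[T]$ is a unit by Lemma \ref{torus}. The ring
$\Z C$ is Noetherian of dimension one. So $M$ is the sum of a free and an
invertible module, and $\ma\oplus\mb\simeq\Z C\oplus(\ma\otimes\mb)$ for
invertible $\ma,\mb$. Hence $u(\ma)=[T_\ma]/[T]$ is a homomorphism on the finite
group $\Pic(\Z C)$, and we must show that it is trivial.

Let $e\in B(C)$ be the idempotent with $m_C(e)=1$ and all other marks zero. Then
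$1-e$ is a combination of the $[C/D]$ with $D\ne C$. By induction on $|C|$ we have
$(1-e)(u(\ma)-1)=0$. Let $J$ be the ideal generated by all $e(u(\ma)-1)$. It is
enough to show $J^2=0$. For then, if $\ma$ has order $h$,
$$0=e(u(\ma)^h-1)=h\,e(u(\ma)-1).$$

The group $\Pic(\Z C)$ is generated by the maximal ideals whose residue
characteristics avoid any given finite set of primes containing the divisors of
$|C|$. Choose two finite generating sets of this kind, with disjoint sets of
residue characteristics. Each of them gives generators of $J$. So it remains to prove
\begin{equation}\label{square}
e\,([T_{\mm_1}]-[T])\,([T_{\mm_2}]-[T])\equiv0
\end{equation}
for maximal ideals $\mm_i$ whose residue characteristics $p_1\ne p_2$ do not
divide $|C|$.

Write $T_{\mm_i}=T/A_i$. Here $A_i$ is dual to $\Z C/\mm_i$, so it is a simple
$\F_{p_i}C$-module. If $C$ acts trivially on $A_i$, then $A_i\subset T^C=\Gm$. In
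that case $T$ and $T/A_i$ are equivariant $\Gm$-torsors over $T/\Gm$, and
$[T_{\mm_i}]\equiv[T]$.

So assume $A_1^C=A_2^C=0$. Put $G_i=A_i\rtimes C$ and
$G=(A_1\times A_2)\rtimes C$. Let $\Omega_i=G_i/C$, viewed as a $G$-set, and let
$$\theta=e\,(1-[\Omega_1])(1-[\Omega_2])\in B(G).$$
Let $H\subset G$ be hypoelementary with $m_H(e)\ne0$. Then $H$ maps onto $C$. As
$A_i$ is simple, the image of $H$ in $G_i$ is either $G_i$ or a complement to
$A_i$. Now $[H,H]$ has prime power order, while $[G_i,G_i]=A_i$. So for at least
one $i$ the image is a complement, and by Schur--Zassenhaus it is conjugate to
$C$. It has $|A_i^C|=1$ fixed point on $\Omega_i$. Thus $m_H(\theta)=0$, and
$\theta\equiv0$ by Lemma \ref{brauer}.

Let $G$ act on $T\times T$, with $A_i$ translating the $i$-th factor, and let $X$
be a $C$-variety. The group $A_1\times A_2$ acts freely on $T\times T\times X$,
and $(\Omega_i\times T)/A_i\simeq T$ as $C$-varieties. By Remark \ref{stack}(2),
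$$0=\{\theta\,(T\times T\times X)/G\}
=\{e\,([T/A_1]-[T])([T/A_2]-[T])\,X/C\}.$$
This is (\ref{square}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{coarse}]
The table of marks is triangular, and subgroups of hypoelementary groups are
hypoelementary. So $1=\theta+\sum c_H[G/H]$, where the $H$ are hypoelementary,
$c_H\in\Q$, and $\theta$ is as in Lemma \ref{brauer}. That lemma gives
$$\{X/G\}-[X/G]=\sum c_H\big(\{X/H\}-[X/H]\big).$$
We may therefore assume $G=P\rtimes C$, with $P$ a $p$-group and $C$ cyclic of
order prime to $p$. By hypothesis $P$ is abelian.

Let $G$ act on $\Gm$ by translations through a faithful character of $C$.
Replacing $X$ by $X\times\Gm$ multiplies $\{X/G\}$ by $\LL-1$. It does the same to
$[X/G]$: over the locus where points of $X/P$ have stabilizer $D\subset C$, the
new quotient is a torsor under $\Gm/D\simeq\Gm$. So we may assume that all
stabilizers lie in $P$. After stratifying and passing to a normalizer, which still
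contains $P$, they all equal one normal subgroup $A\subset P$. Then $C$ acts
freely on $Z=X/P$.

Choose a surjection $(\Z C)^r\to\Hom(P,k^*)$ of $C$-modules. It gives an
equivariant embedding $P\subset T^r$. Let $G$ act on $T^r$, with $P$ acting by
translations. This is the torus of a representation as in Lemma \ref{torus}, in
which $\Omega$ is a union of $r$ copies of $C$. As $G$ acts freely on $X\times T^r$,
$$\{Q_\Omega X/G\}=[(X\times T^r)/G].$$

The variety on the right is a torsor over $Z/C$ under the family of tori
$(Z\times T^r/A)/C$. The map $(x,t)\mapsto t^{|P|}$ shows that its class is killed
by $|P|$. Over the residue field of any scheme point of $Z/C$, the torus splits in
an extension of degree dividing $|C|$. So by Hilbert's Theorem 90 the class is
there also killed by $|C|$, and hence vanishes. The torsor is therefore trivial
over the strata of some stratification.

The character group of $T^r/A$ has $p$-power index in $(\Z C)^r$. It is projective
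because $\Z_pC$ is a product of discrete valuation rings. Lemmas \ref{genus} and
\ref{torus}, and the freeness of the action on $Z$, now give
$$\{Q_\Omega X/G\}=[(Z\times T^r/A)/C]=[Q_\Omega Z/C]=[Q_\Omega X/G].$$
The same holds with $X\times C/D$ in place of $X$, for every $D\subset C$. As
$Q_\Omega$ is a unit of $B(C)$, the proposition follows.
\end{proof}

We turn to the counterexamples.

\begin{proof}[Proof of Theorem \ref{main}(2)]
A nonabelian $p$-group $P$ satisfies $Z(P)\cap[P,P]\ne1$. Replacing a $P$-variety
$X$ by $G\times^PX$ changes neither the quotient of $X$ nor those of the $I_aX$.
So it suffices to find a connected example when there is an element
$c\in Z(G)\cap[G,G]$ of prime order $p$. Put $\bar G=G/\langle c\rangle$ and fix
$n\ge p+3$.

Choose a representation $V$ of dimension greater than $p$ on which $c$ acts as
$\zeta_p$. Let $B$ be the Grassmannian of $p$-dimensional subspaces of $V$, with
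tautological bundle $\U$. Let $W$ be a sum of copies of the regular representation
of $\bar G$, of dimension $w>2n$. Let $M\to B$ be the bundle of lines in
$\U\oplus(W\otimes\O_B)$. Then
$$M^c=(B\times\P(W))\sqcup\P(\U),$$
and the two pieces have codimensions $p$ and $w$. If $g\notin\langle c\rangle$,
its eigenspaces on $W$ have dimension at most $w/2$, so $M^g$ has codimension at
least $w/2>n$.

Pulling back a very ample linear system from $M/G$ gives a base point free system
of invariant ample divisors. Let $X$ be an $n$-dimensional intersection of general
members. By Bertini's theorem $X$ is smooth and connected, and meets
$B\times\P(W)$ transversally in a smooth connected variety $F$ of dimension
$n-p\ge3$. It misses $\P(\U)$ and the $M^g$ with $g\notin\langle c\rangle$. So $G$
acts freely outside $F$, and $\bar G$ acts freely on $F$. The normal bundle of $F$
is the restriction of $\U\boxtimes\O(1)$, on which $c$ acts as $\zeta_p$. Hence
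the action is Gorenstein, and $c^i$ has age $i$ for $0<i<p$.

On the blowup of $X$ along $F$, the element $c$ acts as a reflection along the
exceptional divisor. So the quotient $Y$ of the blowup by $G$ is smooth. It is
crepant over $X/G$, because the discrepancy of the blowup and the coefficient of
the ramification divisor are both $p-1$. Put $S=F/\bar G$ and
$E=\P(\U|_F)/\bar G$. Then $E\to S$ is smooth with fibres $\P^{p-1}$, and the
difference of the two sides of (\ref{mckay}) is
$$[E]-[S\times\P^{p-1}].$$

We claim that the degrees of line bundles of $E$ on the fibres form the group
$p\Z$. The relative anticanonical bundle has degree $p$. By the
Grothendieck--Lefschetz theorem $\Pic(F)$ is generated by $\det\U$ and
$\O_{\P(W)}(1)$. Both have natural $G$-linearizations in which $c$ acts trivially.
So a line bundle of fibre degree $d$ on $\P(\U|_F)$ has a linearization in which
$c$ acts as $\zeta_p^{-d}$. Any other linearization differs from it by a character
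of $G$, which is trivial on $c\in[G,G]$. If the bundle comes from $E$, then $c$
acts trivially, and $p\mid d$. This proves the claim.

By the Lefschetz theorem $H^2(F,\O_F)=0$, and so $H^2(E,\O_E)=0$. Thus
$H^2(E,\Z_p)$ is generated by classes of line bundles (we suppress Tate twists).
The Leray spectral sequence gives an exact sequence
$$H^2(E,\Z_p)\to\Z_p\to H^3(S,\Z_p)\to H^3(E,\Z_p)\to H^1(S,\Z_p).$$
The first map is the fibre degree, so its cokernel is $\Z/p$. The last group is
torsion free. Hence $t_3(E)=t_3(S)-1$, whereas $t_3(S\times\P^{p-1})=t_3(S)$. By
Lemma \ref{measure} the difference is not zero in $\Kh$.
\end{proof}

\section{A quotient of an abelian fourfold}

Let $C_0$ be the elliptic curve with an automorphism $i$ of order $4$. The matrices
$$g_1=\begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad
g_2=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$$
generate a group $G\simeq Q_8$ of automorphisms of $A=C_0\times C_0$. It acts on
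$V=T_0A$ with determinant $1$. Let $C_1,C_2$ be elliptic curves which are not
isogenous, and let $s_j\in C_j$ have order $2$. Let $g_1,g_2$ act on
$B=C_1\times C_2$ as the translations by $(s_1,0)$ and $(0,s_2)$. This is a free
action of $\bar G=G/\{\pm1\}$. We show that $X=A\times B$ satisfies Theorem
\ref{four}.

\begin{proof}[Proof of Theorem \ref{four}]
The action preserves the product symplectic form. The only nontrivial element with
fixed points is $-1$, and $X^{-1}=A[2]\times B$. Blowing up this surface and
dividing by $G$ gives a crepant resolution $Y$, as above. For $x\in A[2]$ with
stabilizer $G_x$ put $S_x=B/G_x$ and $E_x=(\P(V)\times B)/G_x$. The difference of
the two sides of (\ref{mckay}) is the sum of $[E_x]-[S_x\times\P^1]$ over the
orbits in $A[2]$.

If $G_x\ne G$, then $G_x$ is cyclic and fixes a point of $\P(V)$. So $E_x\to S_x$
has a section, and the term vanishes. The remaining terms all equal
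$[E]-[S\times\P^1]$, where $E=E_0$ and $S=S_0$. We apply Lemma \ref{measure} with
$p=2$. The surface $S$ is the product of the curves $C_j'=C_j/\langle s_j\rangle$,
which are not isogenous. So $\Pic(S)$ is generated by the pullbacks from the
factors, and $n_1(S\times\P^1)=3$. The group of divisors on $E$ modulo numerical
equivalence also has rank $3$. To get $n_1(E)\le2$ it suffices to show that
$h=-K_{E/S}$ is not divisible by $2$ in this group, but has even degree on every curve.

If $h$ were divisible by $2$, some line bundle on $E$ would have degree $1$ on the
fibres. Its pullback to $\P(V)\times B$ is $\O(1)\boxtimes\N$, where $\N$ has a
$G$-linearization in which $-1$ acts as $-1$. So $g_1$ and $g_2$ give lifts to
$\N$ of the two translations, with commutator $-1$. This commutator does not
depend on the lifts. But $\N=\N_1\boxtimes\N_2$ with $\N_j\in\Pic(C_j)$, so there
are lifts which act on separate factors and commute. This is a contradiction.

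The class of the extension $G\to\bar G$ in $H^2(\bar G,\F_2)$ is $a^2+ab+b^2$,
where $a,b$ are dual to $g_1,g_2$. On $S$ the classes $a$ and $b$ come from
$H^1(C_1',\F_2)$ and $H^1(C_2',\F_2)$, so $a^2=b^2=0$ there. The class $ab$ has
degree zero on the fibres of both projections, hence on all curves in $S$.

Now let $\Gamma\to E$ be a morphism from a smooth projective curve. By what we
just saw, the pullback of the $\bar G$-torsor $B\to S$ to $\Gamma$ lifts to a
$G$-torsor. So $E\times_S\Gamma=\P(\mathcal V)$, where the associated bundle
$\mathcal V$ has trivial determinant. The pullback of $h$ to $\P(\mathcal V)$ is
$\O(2)$. Hence $h$ has even degree on $\Gamma$.
\end{proof}

Taking products with projective spaces, whose classes are units in $\Kh$, gives
counterexamples in every dimension at least $4$.

\section{Remarks and Speculations}

(1) For $n\ge4$ the group $\mathfrak S_n$ has a nonabelian Sylow $2$-subgroup. So
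the formula for $[S^{[n]}]$ in \cite{Go} depends on the particular action, and is
not an instance of a formula for all actions of $\mathfrak S_n$.

(2) For nonabelian groups with abelian Sylow subgroups, and $\dim X\ge4$, we have
proved (\ref{mckay}) only in $\Kh$. We do not know whether it holds in $K_0(V_k)$.
Our examples also say nothing on whether birational Calabi--Yau manifolds have the
same class in $K_0(V_k)$, since their classes agree in $\Kh$.

(3) In \cite{Go}, formula (\ref{mckay}) was meant to lead to an isomorphism of
rational Chow motives by way of Conjecture 2.5 there. That conjecture says that
effective Chow motives with the same class in the Grothendieck ring of motives are
isomorphic. The application survives the failure of (\ref{mckay}).

\begin{prop}
Assume \cite{Go}, Conjecture 2.5. For a Gorenstein action on a projective $X$ and
a crepant resolution $Y$, there is an isomorphism of rational Chow motives
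$h(Y)\simeq\bigoplus_a h(I_aX/G)\otimes L^a$.
\end{prop}

\begin{proof}
Call the two motives $M$ and $N$. By \cite{D-L}, \cite{Ya}, \cite{L-P} they have
the same class in the Grothendieck ring of rational Chow motives completed by
dimension. So there are motives $M',N'$, each a sum of direct summands of motives
$h(Z)\otimes L^{-i}$ with $i>\dim Z$, such that $M\oplus M'$ and $N\oplus N'$ have
the same class. After a twist which makes everything effective, the conjecture
gives $M\oplus M'\simeq N\oplus N'$. For $U$ and $Z$ smooth, projective and connected,
\begin{align*}
\Hom(h(U),h(Z)\otimes L^{-i})&=CH^{\dim U+i}(U\times Z)_\Q,\\
\Hom(h(Z)\otimes L^{-i},h(U))&=CH^{\dim Z-i}(U\times Z)_\Q.
\end{align*}
Both groups vanish for $i>\dim Z$. So the isomorphism is block diagonal, and
$M\simeq N$.
\end{proof}

\end{document}
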